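# Universal Steiner trees in Euclidean space: the exponent is 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the optimal stretch of a universal Steiner tree, in the worst case over $n$-point Euclidean sets, is $\log^{3/2}n$ up to powers of $\log\log n$. The previous bounds were $\Omega(\log n/\log\log n)$ and $O(\log^2 n)$. Our lower bound is the first superlogarithmic one for any class of metrics or graphs, so universal Steiner trees of stretch $O(\log n)$ do not always exist. The upper bound uses a hierarchy of noisy Voronoi diagrams and also applies to universal TSP.

## 1. Introduction

Let $X$ be an $n$-point metric space with a root $o$, and let $T$ be a tree on $X$. For $o\in S\subseteq X$, let $T[S]$ be the union of the tree paths from $S$ to $o$. The *stretch* of $T$ is
$$\max_{S\ni o,\ |S|\ge2}\ \frac{\operatorname{length}(T[S])}{\operatorname{mst}(S)},$$
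where $\operatorname{mst}(S)$ is the length of a minimum spanning tree of $S$. Using an optimal Steiner tree in the denominator changes the ratio by a factor of at most 2.

The *universal Steiner tree* problem, introduced by Jia, Lin, Noubir, Rajaraman and Sundaram [1], asks how small the stretch can be. In *universal TSP* one fixes a cyclic order of $X$ and compares the induced tour of each $S$ with its optimal tour.

### Previous results

- Gupta, Hajiaghayi and Räcke [2] achieved stretch $O(\log^2n)$ for both problems in every metric. To my knowledge, this was also the best bound for Euclidean sets of unrestricted dimension.
- Filtser [3] achieved $\tilde O(d^3)\log n$ in doubling dimension $d$.
- When $T$ must be a subgraph of a given graph, Busch et al. [4] achieved $O(\log^7n)$.
- The best lower bound was $\Omega(\log n)$, even in the subgraph version. For Euclidean sets it was $\Omega(\log n/\log\log n)$. Both are derived in [1] from lower bounds for online Steiner tree [5, 6].
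- For a random tree and a set $S$ fixed in advance, the optimal expected stretch is $\Theta(\log n)$ [7, 8].

The gap between the upper and lower bounds has been open since [1]; see the discussion in [4]. In particular, it was unknown whether $O(\log n)$ is always achievable.

### New results

**Theorem 1.** For every large $n$ there is a rooted $n$-point Euclidean set on which every tree has stretch
$$\Omega\big(\log^{3/2}n\,/\,(\log\log n)^{7/2}\big).$$

**Theorem 2.** Every rooted $n$-point Euclidean set, in any dimension, has a universal Steiner tree and a universal TSP order of stretch
$$O\big(\log^{3/2}n\,(\log\log n)^3\big).$$

Theorem 1 answers the $O(\log n)$ question negatively and separates the deterministic problem from the randomized one. Together the theorems determine the Euclidean exponent for trees. For general metrics the exponent now lies in $[3/2,2]$, and we do not determine it. We prove no new lower bound for universal TSP.

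### Method

The upper bound builds on Filtser's Noisy-Voronoi analysis for Steiner point removal [9], which has three steps:

1. Perturb a Voronoi diagram by memoryless random magnitudes.
2. Following Cheung [10], cut a path into intervals so short that a cell usually takes an interval whole.
3. Dominate the resulting charges by subcritical branching processes, and apply concentration to their sum rather than to each charge.

That analysis has to control only polynomially many shortest paths, whereas we must control the tours of all $2^n$ subsets. We therefore apply concentration to the sum of the charges *over all scales at one point*. The arbitrary shape of a tour inside one interval is handled by Gaussian chaining, in an averaged form similar to [11]. The cost of chaining telescopes over scales, as in [7]. The diagram itself is related to exponential shifts [12] and to Euclidean ball carving [13].

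The lower bound shows that any bounded partition of $\mathbb R^d$ has many nearby points where almost $d$ cells meet, with different cells at each point. It uses a barycentre map and a Jacobian estimate in the spirit of Besson, Courtois and Gallot [14].

Throughout, $n$ exceeds a sufficiently large absolute constant, and $B(x,\rho)$ is a closed Euclidean ball. For a partition $\mathcal P$, we write $\mathcal P(S)$ for the set of its clusters that meet $S$.

## 2. The noisy Voronoi hierarchy

Let $X\subset\mathbb R^N$, and put
$$L=\ln n,\qquad H=\lceil 2\log_2L\rceil .$$
Let $\varphi$ be the standard Gaussian density on $\mathbb R^N$.

**One diagram.** A *diagram at scale $s$* is a Poisson process of *sites* $(t,h)\in\mathbb R^N\times(0,\infty)$ with Lebesgue intensity. A point $y$ chooses the site minimizing $h/\varphi(t-y/s)$. This is a Voronoi diagram in which the centre $st$ has random magnitude $1/h$.

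Fix a *base point* $x$, and change variables to
$$\zeta=t-x/s,\qquad \tau=h/\varphi(\zeta).$$
The intensity becomes $\varphi(\zeta)\,d\zeta\,d\tau$. Rank the sites by increasing $\tau$. Then $\tau_1<\tau_2<\cdots$ is a unit-rate Poisson process, and $\zeta_1,\zeta_2,\dots$ are independent standard Gaussian vectors, independent of the $\tau$'s. Expanding the Gaussian density shows that
$$y\text{ chooses the rank }m\text{ minimizing }\ \ln\tau_m-\langle\zeta_m,y-x\rangle/s. \tag{1}$$
In particular, $x$ chooses rank 1. We also use the standard fact that the variables
$$E_j=j\ln(\tau_{j+1}/\tau_j),\qquad j\ge1, \tag{2}$$
are independent exponentials of mean 1.

**The hierarchy.** Call an integer level $i$ *active* if $n^{-20}\le 2^i/|x-y|\le n^{20}$ for some distinct $x,y\in X$. There are at most $n^3$ active levels.

Above the highest active level there is one node per level. If $i$ is active, each level-$(i+1)$ node receives its own independent diagram at scale $2^i$, and the sites of that diagram are its children. If $i$ is inactive, each level-$(i+1)$ node has a single child, which we give rank 1.

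Each point of $X$ descends through the hierarchy by choosing a child at every node. Let $\mathcal P_i$ be the partition of $X$ by level-$i$ nodes. These partitions are nested.

Given a base point $x$, we label the children of *every* node by their ranks as seen from $x$. The relabelling at a node depends only on that node's diagram. Hence the sequences $(\tau_m,\zeta_m)_m$ at different nodes remain independent. The point $x$ follows the *spine*, on which all ranks are 1. A node $u$ of rank $m\ge2$ has *gap* $\sigma_u=\ln(\tau_m/\tau_1)$, computed in its parent's diagram.

**Lemma 3.** With probability at least $1-4n^{-3}$, the following hold for all levels $i$ and all $x,y\in X$.

(a) Every cluster of $\mathcal P_i$ has diameter at most $8\sqrt L\,2^i$.

(b) If $|y-x|\le2^i$ and the level-$i$ node $u$ containing $y$ has rank at least 2 as seen from $x$, then $\sigma_u\le9\sqrt L\,|y-x|/2^i$.

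*Proof.* Fix an active $i$ and $x\ne y$, and let $e=(y-x)/|y-x|$. In the diagram of the level-$(i+1)$ node containing $y$, let $t(x)$ and $t(y)$ be the locations of the sites that $x$ and $y$ would choose. Each of
$$\langle t(x)-x/2^i,e\rangle,\qquad \langle t(y)-y/2^i,e\rangle$$
is standard normal. There are at most $2n^5$ such variables, so with probability at least $1-4n^{-3}$ all have absolute value at most $4\sqrt L$.

Taking $t(x)=t(y)$ gives (a) at active levels. At an inactive level $i$, a pair violating (a) would satisfy $|x-y|>n^{20}2^i$. It would then already be separated at an active level $j>i$ with $2^j=\Theta(|x-y|/n)$.

For (b), rule (1) gives
$$\sigma_u\le\langle t(y)-t(x),y-x\rangle/2^i\le(8\sqrt L+1)\,|y-x|/2^i.\qquad\blacksquare$$

## 3. Proof of Theorem 2

Call a level $i^*$ *central* if all levels within $12\log_2n$ of it are active. Write $i_*=i^*-\lceil2\log_2n\rceil$.

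### 3.1 Cuts made at much larger scales

Let $K_i(x)\ge1$ be the number of level-$(i+H)$ nodes containing a point of $X\cap B(x,2^i)$.

**Lemma 4.** Fix $x\in X$ and a central level $i^*$. Outside an event of probability at most $2n^{-7}$, the conclusions of Lemma 3 imply
$$\sum_{i=i_*}^{i^*}K_i(x)=O(L).$$

*Proof.* Use base point $x$, and put $\kappa=9\sqrt L\,2^{-H}=o(1)$. Give each node $u$ of rank at least 2 the *lifetime*
$$\ell_u=\#\{b\in\mathbb Z_{\ge0}:\sigma_u\le\kappa2^{-b}\}.$$
Call a node *live* if every ancestor $u$ of rank at least 2, lying $b\ge0$ levels above it, satisfies $b<\ell_u$. Here a node counts as its own ancestor. The parent of a live node is live. By Lemma 3(b), every node counted by $K_i(x)$ is live.

Put $j^+=i^*+H+\lceil10\log_2n\rceil$. Suppose a live node at level at most $i^*+H$ does not descend from the spine node at level $j^+$. Then some child of a spine node has gap at most $n^{-10}$. By (2) and a union bound over active levels, this has probability at most $n^{-7}$.

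It therefore suffices to count the live descendants of that spine node in the $J=O(L)$ levels from $j^+$ down to $i_*+H$.

Let $Y$ be the sum of the lifetimes of a given node's children of rank at least 2. A child of lifetime $b+1$ has its $\tau$-value in an interval of length at most $2\kappa2^{-b}\tau_1$ just above $\tau_1$. The exponential formula for Poisson processes gives
$$\mathbb E\big[(3/2)^Y\mid\tau_1\big]\le\exp\Big(\sum_{b\ge0}2\kappa2^{-b}\tau_1(3/2)^{b+1}\Big)=e^{12\kappa\tau_1}.$$
Thus $\mathbb E(3/2)^Y\le1/(1-12\kappa)\le1.1$.

Explore the live nodes from the top down, revealing one node's diagram at each step. The resulting values $Y_1,Y_2,\dots$ are independent copies of $Y$; if the exploration ends, continue the sequence with fresh copies.

Charge each discovered live node off the spine to its nearest ancestor $u$ of rank at least 2. The node $u$ receives at most $\ell_u$ charges. So after $q$ steps, at most $J+Y_1+\dots+Y_q$ live nodes have been discovered.

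If there are more than $q\ge2J$ live nodes, it follows that $Y_1+\dots+Y_q\ge q/2$. This has probability at most $1.1^q(3/2)^{-q/2}\le0.9^q$. Take $q=\max\{2J,\lceil70L\rceil\}$. ∎

### 3.2 One interval of a tour

For a finite nonempty set of ranks $A=\{m_1<\dots<m_q\}$ in one diagram, define
$$G(A)=\sum_{a=1}^q\ln\frac{\tau_{m_a}}{\tau_{\lceil a/2\rceil}}\ \ge0 .$$
We compare $m_a$ with rank $\lceil a/2\rceil$, rather than with rank 1, so that no site is used in many comparisons.

**Lemma 5.** There is an absolute constant $C_1\ge1$ such that, for all $\lambda\ge C_1$,
$$\sum_{A\ne\{1\}}6^{|A|}\,\mathbb E\,e^{-\lambda G(A)}\le C_1/\lambda .$$

*Proof.* Let $c_j=\#\{a:\lceil a/2\rceil\le j<m_a\}$, so $c_j\le2j$. By (2), $G(A)=\sum_jc_jE_j/j$, and hence
$$\mathbb E\,e^{-\lambda G(A)}=\prod_j(1+\lambda c_j/j)^{-1}. \tag{3}$$
Define $\lambda_0$ by $1+2\lambda_0=e^{60}$. Then $1+\lambda_0z\ge e^{30z}$ on $[0,2]$. Also $\sum_jc_j/j\ge\sum_a\ln(m_a/\lceil a/2\rceil)$. Therefore
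$$\mathbb E\,e^{-\lambda_0G(A)}\le\prod_a\big(\lceil a/2\rceil/m_a\big)^{30}.$$

Every ratio in this product is at most $\min\{1,q/m_a\}$. It is at most $2/3$ whenever $m_a\ge2$, which holds for at least $q/2$ indices when $A\ne\{1\}$. Since $\sum_m\min\{1,q/m\}^2\le2q$, the sets of size $q$ contribute at most
$$6^q(2/3)^{14q}\frac{(2q)^q}{q!}\le\big(12e\,(2/3)^{14}\big)^q\le2^{-q}.$$
So the sum is at most 1 when $\lambda=\lambda_0$.

Finally, $c_1\ge1$ when $A\ne\{1\}$. Raising $\lambda_0$ to $\lambda$ multiplies the first factor of (3) by at most $(1+\lambda_0)/\lambda$ and increases no other factor. Take $C_1=1+\lambda_0$. ∎

From now on, set
$$\lambda=C_1H,\qquad w=\frac1{108\lambda},\qquad \nu_j(z)=\max\{1,\,|X\cap B(z,w2^j)|\}.$$
Let $\mathcal F_i$ be the $\sigma$-field generated by all diagrams at scales at least $2^i$.

**Lemma 6.** Fix $x\in X$ and a level $i$ such that $i,\dots,i+H$ are active. There is an $\mathcal F_i$-measurable variable $D_i(x)\ge0$ with
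$$\mathbb E\big[e^{D_i(x)}\mid\mathcal F_{i+H}\big]\le4$$
and with the following property. For **every** 1-Lipschitz curve $\gamma:P\to B(x,2w2^i)$ on an interval $P$ of length $w2^i$, the set $W=X\cap\gamma(P)$ satisfies
$$|\mathcal P_i(W)|\le4K_i(x)+2D_i(x)+\frac1{|P|}\int_P\sum_{r=0}^H\ln\frac{\nu_{i+3}(\gamma(\theta))}{\nu_{i-r}(\gamma(\theta))}\,d\theta. \tag{4}$$

*Proof.* Translate and rescale so that $x=0$ and $i=0$. Use base point $x$ and condition on $\mathcal F_H$. This fixes the $K=K_0(x)$ level-$H$ nodes counted by $K_0(x)$, which we call *top nodes*. Every point of $W$ lies in a top node.

*Step 1: weights on forests.* A *forest* $F$ is a finite set of level-0 descendants of the top nodes, together with their ancestors up to level $H$. Nodes are named by their ranks, so the forests form a fixed countable family.

Suppose a node of $F$ has children in $F$ of ranks $m_1<\dots<m_q$. If $m_a\ge2$, call that child a *deviation*. Its *rival* is its sibling of rank $\lceil a/2\rceil$, which need not belong to $F$.

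Let $k(F)$ be the number of deviations. Then $F$ has at most $K+k(F)$ leaves. Let $G(F)$ be the sum of $G(\{m_1,\dots,m_q\})$ over the internal nodes of $F$, and put
$$\omega(F)=3^{-K}e^{k(F)-\lambda G(F)}.$$
We claim that
$$\mathbb E\sum_F\omega(F)\le1. \tag{5}$$
Let $z_b$ be the expected sum of $e^{k-\lambda G}$ over the finite trees rooted at a given level-$b$ node with all leaves at level 0. Then $z_0=1$. As long as $z_b\le2$, independence and Lemma 5 give
$$z_{b+1}\le z_b+\sum_{A\ne\{1\}}(ez_b)^{|A|}\,\mathbb E\,e^{-\lambda G(A)}\le z_b+1/H .$$
Hence $z_H\le2$, and the left side of (5) is $3^{-K}(1+z_H)^K\le1$.

*Step 2: definition of $D$.* For a deviation $v$ at level $j$, put $\xi_v=2^{-j}(\zeta_v-\zeta_{\mathrm{rival}(v)})$. Each Gaussian vector $\zeta$ occurs in at most three of the $\xi_v$. So for fixed vectors $b_v$ of norm at most 1, the sum $\sum_v\langle\xi_v,b_v\rangle$ is a centred Gaussian of variance at most $6k(F)$. Thus
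$$\mathbb E\exp\sum_v\langle\xi_v,b_v\rangle\le e^{3k(F)}. \tag{6}$$

Let $U=X\cap B(0,3w)$ and $\rho_r=6w2^{-r}$. For each forest and each $0\le r\le H+1$, define an auxiliary experiment $\pi_r$ that produces one vector $b_v$ per deviation. All choices below are uniform and independent.

- For $r=0$: choose $y\in U$ and set every $b_v=y$.
- For $1\le r\le H$: choose $y_a,y_a'\in U$ for each $a\in\{1,\dots,2^r\}$. Give each $v$ an index $a(v)\in\{1,\dots,2^r\}$, and set $b_v=y_{a(v)}-y'_{a(v)}$.
- For $r=H+1$: choose $y_v,y_v'\in U$ for each $v$, and set $b_v=y_v-y_v'$.

Define
$$\Phi_r(F)=\mathbb E_{\pi_r}\Big[\mathbf 1\{|b_v|\le\rho_r\text{ for all }v\}\,\exp\Big(\rho_r^{-1}\sum_v\langle\xi_v,b_v\rangle-3k(F)\Big)\Big],$$
$$D=D_0(x)=\ln\Big(1+\sum_F\omega(F)\Big(1+\sum_{r=0}^{H+1}2^{-r}\Phi_r(F)\Big)\Big).$$
The variable $\Phi_r(F)$ depends only on the $\zeta$'s and has mean at most 1 by (6). The weight $\omega(F)$ depends only on the $\tau$'s. So (5) gives $\mathbb Ee^D\le4$. Note that $D$ does not depend on any curve.

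For a forest $F$, write $k=k(F)$ and $\Gamma=D-\ln\omega(F)$. By the definition of $D$, we have $\Gamma\ge0$ and $\ln\Phi_r(F)\le\Gamma+r$. Let $\mathcal A$ be any event of $\pi_r$ on which all $|b_v|\le\rho_r$. Restricting to $\mathcal A$ and applying Jensen's inequality gives
$$\sum_v\big\langle\xi_v,\mathbb E_{\pi_r}[b_v\mid\mathcal A]\big\rangle\le\rho_r\Big(3k+\Gamma+r+\ln\frac1{\pi_r(\mathcal A)}\Big). \tag{7}$$

*Step 3: chaining.* Take any curve as in the statement, with $W\neq\emptyset$. Let $F$ consist of the nodes at levels $0,\dots,H$ that contain a point of $W$. For each deviation $v$, choose a point $x_v=\gamma(\theta_v)\in W$ that lies in $v$. This point prefers $v$ to its rival, so (1) gives
$$G(F)\le\sum_v\langle\xi_v,x_v\rangle. \tag{8}$$

For $0\le r\le H$, split $P$ into $2^r$ equal *arcs of order $r$*. An arc $Q$ is *occupied* if $\gamma(Q)$ meets $X$. For an occupied arc of order $r$, let
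$$U_Q=\{y\in X:\operatorname{dist}(y,\gamma(Q))\le w2^{-r}\},$$
and let $\bar y_Q$ be the mean of $U_Q$. The set $U_Q$ is a nonempty subset of $U$ of diameter at most $3w2^{-r}$. For $r\geq1$ it is contained in $U_{\hat Q}$, where $\hat Q$ is the parent arc. Put
$$g_r=\sum_{Q\text{ occupied of order }r}\ln\frac{|U|}{|U_Q|},\qquad g=\sum_{r=0}^H2^{-r}g_r .$$

Let $Q_r(v)$ be the arc of order $r$ containing $\theta_v$. Then
$$x_v=\bar y_P+\sum_{r=1}^H\big(\bar y_{Q_r(v)}-\bar y_{Q_{r-1}(v)}\big)+\big(x_v-\bar y_{Q_H(v)}\big).$$
These $H+2$ terms equal $\mathbb E_{\pi_r}[b_v\mid\mathcal A_r]$ for the following events.

- $\mathcal A_0$ requires $y\in U_P$. Here $\ln(1/\pi_0(\mathcal A_0))=g_0$.
- For $1\le r\le H$, identify the indices with the arcs of order $r$. The event $\mathcal A_r$ requires $a(v)=Q_r(v)$ for all $v$, and $y_Q\in U_Q$ and $y'_Q\in U_{\hat Q}$ for all occupied $Q$. Here $\ln(1/\pi_r(\mathcal A_r))\le kr+2g_r$.
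- $\mathcal A_{H+1}$ requires $y_v=x_v$ and $y_v'\in U_{Q_H(v)}$ for all $v$. Here $\ln(1/\pi_{H+1}(\mathcal A_{H+1}))\le2kL\le2^{H+1}k$.

On $\mathcal A_r$ we have $|b_v|\le\rho_r$ for every $v$. Summing (7) over $r$ and using (8),
$$G(F)\le6w\,(9k+2\Gamma+2+2g).$$

Let $Z=k+\Gamma=D+K\ln3+\lambda G(F)$. Since $6w\lambda=1/18$ and $\Gamma\ge0$, we get $\lambda G(F)\le Z/2+(1+g)/9$. Therefore
$$k\le Z\le2D+2K\ln3+\tfrac29(1+g).$$
It follows that $|\mathcal P_0(W)|\le K+k\le4K+2D+g$.

Finally, let $\theta$ lie in an occupied arc $Q$ of order $r$. Then $U\subseteq B(\gamma(\theta),5w)$, so $|U|\le\nu_3(\gamma(\theta))$. Also $|U_Q|\ge\nu_{-r}(\gamma(\theta))$. The integrand in (4) is nonnegative everywhere, so $g$ is at most the last term of (4). ∎

### 3.3 Summing over scales

**Proposition 7.** With probability at least $1-1/n$, the conclusions of Lemma 3 hold, and so does the following. For every $S\subseteq X$ with $M=\operatorname{mst}(S)>0$, define $i^*$ by $2M\le w2^{i^*}<4M$. Then
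$$\sum_{i\le i^*}2^i\,|\mathcal P_i(S)|=O(H^3L)\cdot M. \tag{9}$$

*Proof.* Fix $x\in X$ and a central level $i^*$. Consider the levels of $[i_*,i^*]$ in one residue class modulo $H$. Iterating the conditional bound of Lemma 6 over these levels gives
$$\mathbb E\exp\sum_iD_i(x)\le4^{2\log_2n+2}=16n^4 .$$
By Markov's inequality and a union bound over the $H$ classes,
$$\sum_{i=i_*}^{i^*}D_i(x)\le13HL \tag{10}$$
with probability at least $1-n^{-7}$.

There are at most $n^4$ pairs $(x,i^*)$. So with probability at least $1-1/n$, the conclusions of Lemmas 3 and 4 and the bound (10) hold for all of them. The rest of the proof is deterministic.

Given $S$, we have $1\le2^{i^*}/\operatorname{diam}(S)\le n^2$, so its level $i^*$ is central. The levels below $i_*$ contribute at most $n2^{i_*}\le M$ to (9).

Let $M'=w2^{i^*}$. Walking around a minimum spanning tree of $S$ gives a 1-Lipschitz curve $\gamma:[0,M')\to\mathbb R^N$ that visits all of $S$. Let $x(\theta)$ be a point of $X$ nearest to $\gamma(\theta)$, with ties broken by a fixed order.

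For $i_*\le i\le i^*$, cut $[0,M')$ into intervals $P$ of length $w2^i$. If $\gamma(P)$ meets $X$, then $\gamma(P)\subseteq B(x(\theta),2w2^i)$ for every $\theta\in P$. Apply (4) with base point $x(\theta)$, integrate over $\theta\in P$, and sum over the intervals:
$$w2^i|\mathcal P_i(S)|\le\int_0^{M'}\Big(4K_i(x(\theta))+2D_i(x(\theta))+\sum_{r=0}^H\ln\frac{\nu_{i+3}(\gamma(\theta))}{\nu_{i-r}(\gamma(\theta))}\Big)d\theta .$$

Now sum over $i$ inside the integral. The first term contributes $O(L)$ by Lemma 4, and the second contributes $O(HL)$ by (10). For each $r$, the logarithms telescope to at most $(r+3)L$, because $1\le\nu_j\le n$. The total is $O(H^2L)M'$. Since $M'<4M$ and $1/w=O(H)$, this proves (9). ∎

### 3.4 The tree and the tour

Fix a hierarchy satisfying Proposition 7.

**The tree.** Order $X$ by distance from $o$, breaking ties arbitrarily. The *leader* of a cluster is its first point. For $y\ne o$, let $i(y)$ be the highest level at which $y$ leads its cluster. It exists because clusters are singletons at low levels and equal $X$ at high levels.

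If $|y-o|\le2^{i(y)}$, make $o$ the parent of $y$. Otherwise, the parent of $y$ is the leader of its level-$(i(y)+1)$ cluster. Parents come earlier in the order, so this defines a tree $T$.

Let $o\in S$, with $M$ and $i^*$ as in Proposition 7. Let $y\ne o$ lie on the tree path from some $s\in S$ to $o$. Every point of that path is within distance $|s-o|\le M\le2^{i^*}$ of $o$. Put $j(y)=\min\{i(y),i^*\}$. We check two facts.

1. *The point $y$ leads the level-$j(y)$ cluster of $s$.* This is clear if $y=s$. Otherwise let $y'$ be the preceding point on the path. By induction along the path, $y$ leads the cluster of $s$ at all levels from $i(y')+1$ to $i(y)$. The parent of $y'$ is not $o$, so $2^{i(y')}<|y'-o|\le2^{i^*}$. Thus $j(y)$ lies in that range of levels.

2. *The parent edge of $y$ has length at most $16\sqrt L\,2^{j(y)}$.* If $i(y)\ge i^*$, the parent is $o$ and the length is at most $2^{i^*}$. Otherwise the bound follows from the definition of the parent and Lemma 3(a).

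Hence
$$\operatorname{length}(T[S])\le16\sqrt L\sum_{i\le i^*}2^i|\mathcal P_i(S)|=O(L^{3/2}H^3)\,M.$$

**The tour.** Order $X$ so that every cluster is an interval, and let $S\subseteq X$ be arbitrary. For two cyclically consecutive points of $S$, let $j\le i^*$ be the largest level, up to $i^*$, at which they are separated. Their distance is at most $16\sqrt L\,2^j$: use Lemma 3(a) if $j<i^*$, and $M\le 2^{i^*}$ if $j=i^*$. At most $|\mathcal P_j(S)|$ consecutive pairs are separated at level $j$. So the same sum bounds the induced tour, while an optimal tour has length at least $M$. This proves Theorem 2. ∎

## 4. Proof of Theorem 1

The notation in this section is independent of Sections 2 and 3. Let $d$ be large, and set
$$\varepsilon=d^{-2},\qquad k=\Big\lfloor\frac d{10\ln d}\Big\rfloor,\qquad\beta=10^{-6}\sqrt d,\qquad\eta=\frac{3\ln d}\beta .$$
Let $B=B(0,12)\subset\mathbb R^d$. Let $X\subset B$ be a finite set containing the root $o=0$, such that every point of $B$ is within $\varepsilon$ of $X$.

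Let $\mathcal C$ be a partition of $X$ into clusters of diameter at most 4. Call $z\in\mathbb R^d$ a *junction* if at least $k$ clusters are within distance $2\varepsilon$ of $z$. For each junction, fix a set $A(z)$ of exactly $k$ such clusters.

**Proposition 8.** Some ball of radius $\eta$ contains $d$ junctions whose sets $A(z)$ are pairwise disjoint.

Besides Brouwer's fixed-point theorem, we use two classical results [15]:

- **Kirszbraun's theorem.** A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same Lipschitz constant.
- **The area inequality.** A Lipschitz map $f:B\to\mathbb R^d$ is differentiable almost everywhere, and $\operatorname{vol}f(B)\le\int_B|\det Df|$.

*Proof.* Suppose the proposition fails. For each $x$, take a maximal pairwise disjoint family of sets $A(z)$ with $z\in B(x,\eta)$, and let $U_x$ be its union. Then $|U_x|\le d^2$, and
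$$U_x\cap A(z)\ne\emptyset\quad\text{for every junction }z\in B(x,\eta). \tag{11}$$

*Step 1: slowly varying weights.* For a junction $x$, let $\mathcal K_x$ be the set of vectors $p\in\mathbb R_{\ge0}^{\mathcal C}$ such that
$$\sum_{C\in A(z)}p_C\ge e^{-\beta|x-z|}-d^{-3}\qquad\text{for every junction }z.$$
This set is nonempty, closed and convex. Let $p_x$ be its element of least Euclidean norm.

The constraints with $|x-z|\ge\eta$ hold automatically. So $p_x$ is supported on clusters within distance $\eta+2\varepsilon\le1$ of $x$. The constraint for $z=x$ gives $\|p_x\|\ge(1-d^{-3})/\sqrt k\ge d^{-1/2}$.

Let $x,y$ be junctions with $\delta:=\beta|x-y|\ge1/200$. By (11) and the triangle inequality,
$$q=e^\delta\big(p_x+d^{-3}\mathbf 1_{U_y}\big)\in\mathcal K_y .$$
Also $\|d^{-3}\mathbf 1_{U_y}\|\le d^{-2}\le\delta\|p_x\|$. Hence $\|p_y\|\le\|q\|\le e^{2\delta}\|p_x\|$, and symmetrically $\|p_x\|\le e^{2\delta}\|p_y\|$.

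Since $p_y$ has least norm in a convex set containing $q$, we have $\langle q,p_y\rangle\ge\|p_y\|^2$. Therefore
$$\langle p_x,p_y\rangle\ge(e^{-3\delta}-\delta)\|p_x\|\|p_y\|\ge(1-4\delta)\|p_x\|\|p_y\|.$$
The unit vectors $\hat p_x=p_x/\|p_x\|$ thus satisfy
$$\|\hat p_x-\hat p_y\|\le\sqrt{8\delta}\le40\beta\,|x-y|.$$

*Step 2: extension.* Take a maximal $1/(200\beta)$-separated set of junctions. By Kirszbraun's theorem, $x\mapsto\hat p_x$ extends from this set to a $40\beta$-Lipschitz map $\mathbb R^d\to\mathbb R^{\mathcal C}$. Project its values onto the unit ball. Then multiply coordinate $C$ by $\min\{1,(2-\operatorname{dist}(x,C))_+\}$. These operations do not change the values on the separated set. The resulting map $u$ has three properties:

- It is $41\beta$-Lipschitz, and $\|u\|\le1$.
- $u_C(x)=0$ whenever $\operatorname{dist}(x,C)\ge2$.
- $\|u(z)\|\ge1-41/200\ge1/2$ at every junction $z$.

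If there are no junctions, take $u=0$.

*Step 3: a barycentre map.* Define
$$v_C(x)=\min\{1,(2-4\|u(x)\|)_+\}\cdot\big(2-\operatorname{dist}(x,C)/\varepsilon\big)_+ .$$
The first factor vanishes at junctions. So at every $x$, fewer than $k$ of the numbers $v_C(x)$ are nonzero. Each $v_C$ is $2d^2$-Lipschitz.

Put $m_C=u_C^2+v_C$ and $m=\sum_Cm_C$. On $B$ we have $m\ge1/16$: either $\|u(x)\|\ge1/4$, or a cluster within $\varepsilon$ of $x$ has $v_C(x)\ge1$. Choose a point $a_C$ in each cluster, and define the Lipschitz map
$$f(x)=\frac1{m(x)}\sum_Cm_C(x)\,a_C,\qquad x\in B.$$
If $m_C(x)>0$, then $|a_C-x|\le6$. Hence $|f(x)-x|\le6$, and $|a_C-f(x)|\le12$ for those $C$.

For $|y|\le6$, the map $x\mapsto x-f(x)+y$ sends $B$ into itself. By Brouwer's theorem it has a fixed point, so $y\in f(B)$. The area inequality now gives
$$\int_B|\det Df|\ge\operatorname{vol}B(0,6)=2^{-d}\operatorname{vol}B. \tag{12}$$

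*Step 4: the Jacobian is too small.* Almost everywhere, $Df=J_1+J_2$, where
$$J_1=\frac2m\sum_Cu_C\,(a_C-f)(\nabla u_C)^{\mathsf T},\qquad J_2=\frac1m\sum_C(a_C-f)(\nabla v_C)^{\mathsf T}.$$
The matrix with columns $u_C(a_C-f)$ has Frobenius norm at most 12, and $Du$ has operator norm at most $41\beta$. Thus
$$\|J_1\|_F\le32\cdot12\cdot41\beta\le\sqrt d/20 .$$

A nonnegative function has zero gradient at any zero where it is differentiable. So $J_2$ has rank less than $k$ and operator norm at most $384kd^2$. In particular $\|Df\|_{\rm op}\le d^4$.

The largest $k$ singular values of $Df$ therefore have product at most $d^{4k}\le e^{0.4d}$. By the rank bound, the remaining ones satisfy $s_{k+j}(Df)\le s_j(J_1)$. By the arithmetic–geometric mean inequality, their product is at most
$$\Big(\frac{\|J_1\|_F^2}{d-k}\Big)^{(d-k)/2}\le10^{-(d-k)}\le e^{-2d}.$$
Hence $|\det Df|\le e^{-1.6d}<2^{-d}$ almost everywhere, contradicting (12). ∎

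**Proof of Theorem 1.** Let $d$ be the largest integer with $(25d^2)^d\le n$, so $d=\Theta(\log n/\log\log n)$. A maximal $\varepsilon$-separated subset of $B$ containing $0$ has at most $(25d^2)^d$ points, by comparing volumes. Add arbitrary points of $B$ to obtain a set $X$ of size $n$.

Let $T$ be any tree on $X$, and regard its edges as continuous segments. Let $h(x)$ be the tree distance from $x$ to $o$. The *anchor* of $x$ is the point at depth $\max\{0,\lfloor h(x)\rfloor-1\}$ on the tree path from $o$ to $x$. Partition $X$ by anchors, and call this partition $\mathcal C$. Each point is within tree distance 2 of its anchor, so the clusters have diameter at most 4.

If a point of $S$ has anchor $a\ne o$, then $T[S]$ contains a path of length 1 descending from $a$. For distinct anchors these paths have disjoint interiors. Hence
$$\operatorname{length}(T[S])\ge|\mathcal C(S)|-1. \tag{13}$$

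Take the $d$ junctions given by Proposition 8. For each such junction $z$ and each $C\in A(z)$, choose a point of $C$ within $2\varepsilon$ of $z$. Let $S$ consist of these points and $o$. Then $|\mathcal C(S)|\ge dk$.

Connect the points around each junction, then connect the $d$ groups, and finally connect the root. This gives
$$\operatorname{mst}(S)\le4\varepsilon kd+d(2\eta+4\varepsilon)+12=O(\sqrt d\,\log d).$$
By (13), the stretch of $T$ is at least
$$\frac{dk-1}{O(\sqrt d\log d)}=\Omega\Big(\frac{d^{3/2}}{\log^2d}\Big)=\Omega\Big(\frac{\log^{3/2}n}{(\log\log n)^{7/2}}\Big).\qquad\blacksquare$$

The proof uses only that tree distances are at least Euclidean distances. So Theorem 1 also holds for trees with additional vertices outside $X$.
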